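\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\I}{{\rm i}}
\newcommand{\E}{{\rm e}}
\newcommand{\Ub}{U^{\rm b}}
\newcommand{\Vb}{V^{\rm b}}
\newcommand{\vg}{v_{\rm g}}
\newcommand{\cU}{{\cal U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Casorati Determinant Asymptotics of All Finite Energy Solutions
of the Discrete Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is proved that every finite energy solution of the defocusing integrable
discrete nonlinear Schr\"odinger (IDNLS) equation on a stable plane wave
background resolves into the dark solitons given by the Casorati determinant.
The convergence is uniform on the lattice, up to a local phase. No smallness,
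weighted decay or spectral condition is imposed, and the number of solitons
may be infinite. The $\ell^2$ condition which expresses finite energy cannot be
replaced by $\ell^r$ for any $r>2$. The travelling waves of finite energy are
also classified.

\medskip\noindent
Keywords: Casorati determinant, Ablowitz--Ladik lattice, dark soliton,
soliton resolution
\end{abstract}

\section{Introduction}

The defocusing nonlinear Schr\"odinger (NLS) equation,
$\I\psi_t=\psi_{xx}-|\psi|^2\psi$, is the standard model for dark solitons.
Its lattice version due to Ablowitz and Ladik~\cite{AL}, the integrable
discrete nonlinear Schr\"odinger (IDNLS) equation, may be normalized as
\begin{equation}
\frac{\I}{a^2}\frac{d\psi_n}{dt}=(1-A^2|\psi_n|^2)(\psi_{n+1}+\psi_{n-1}),
\qquad a>1,\quad s=\sqrt{a^2-1},\quad A=\frac sa .
\label{idnls}
\end{equation}
We fix a real $\theta$ and separate the envelope $u_n$ from the carrier wave by
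$\psi_n=u_n\exp(\I(\theta n-2t\cos\theta))$.

Maruno and Ohta~\cite{MO} solved eq.~\eqref{idnls} by a ratio of Casorati
determinants. Take distinct wave numbers, labelled by a finite set $J$,
\begin{equation}
p_j=\E^{\kappa_j+\I\phi_j},\qquad q_j=1/p_j^*,\qquad
\kappa_j>0,\qquad \cosh\kappa_j=a\cos\phi_j ,
\label{pj}
\end{equation}
where $*$ is the complex conjugate. When the determinants are expanded,
their envelope reads
\begin{equation}
u_n^{J,\eta}=\frac{G_n}{F_n},\qquad
F_n=\sum_{\Lambda\subset J}C_\Lambda\prod_{j\in\Lambda}\E^{2\kappa_jn+\eta_j},\qquad
G_n=\sum_{\Lambda\subset J}C_\Lambda\prod_{j\in\Lambda}\omega_j\E^{2\kappa_jn+\eta_j},
\label{cas}
\end{equation}
\[
C_\Lambda=\prod_{i<j,\ i,j\in\Lambda}C_{ij},\qquad
C_{ij}=\left|\frac{p_i-p_j}{p_ip_j^*-1}\right|^2,\qquad
\omega_j=\frac{a-q_j}{a-p_j}.
\]
It is an exact solution when the real phases $\eta_j$ move as
\begin{equation}
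\eta_j=-2\kappa_jv_jt+\mbox{const},\qquad
v_j=2a\sin(\phi_j-\theta)\frac{\sinh\kappa_j}{\kappa_j}.
\label{vj}
\end{equation}

Dark solitons of the IDNLS equation have also been obtained by inverse
scattering~\cite{VK,ABP}, and the list of exact solutions now includes rogue
waves~\cite{OY}, vector solitons~\cite{FO} and breathers~\cite{CP}. These works
do not show that a general solution approaches the exact ones. Long time
asymptotics are known for the Ablowitz--Ladik lattice on zero
background~\cite{Yamane,CFH,CFW}, for the Toda lattice~\cite{KT,LYZ} and for the
NLS equation on a nonzero background~\cite{CJ}. They come from the steepest
descent method, which gives rates of convergence but needs initial data in
weighted spaces. In the energy space, B\'ethuel, Gravejat and Smets~\cite{BGS}
proved asymptotic stability for small perturbations of an NLS dark soliton.
We are not aware of a soliton resolution theorem for eq.~\eqref{idnls} on a
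nonzero background, nor of one in the whole energy space for the Toda lattice or
the NLS equation with dark solitons.

A second line of work concerns limit points. Building on Breimesser and
Pearson~\cite{BP}, Remling~\cite{R1} proved that the limits of a Jacobi matrix
under space translation are reflectionless on its absolutely continuous spectrum;
the unitary case is treated in ref.~\cite{BRZ}. Kotani~\cite{Kotani} found an
analogue for time limits of the KdV flow with special initial data, and
ref.~\cite{R2} asks for which evolutions this kind of argument works. For soliton
resolution such a statement is needed along every path in the $(n,t)$ plane.

The purpose of this paper is to show that the family \eqref{cas} governs
\emph{every} solution of finite energy, that is, every solution whose initial
value satisfies
\begin{equation}
\sup_nA|u_n|<1,\qquad
\sum_n\left(|u_{n+1}-u_n|^2+(1-|u_n|^2)^2\right)<\infty .
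\label{fe}
\end{equation}
The first condition is required for the logarithmic energy of \S2 to be defined.
Such data need not have limits as $n\to\pm\infty$, as
$u_n=\exp(\I|n|^{1/4})$ shows, so the usual scattering theory does not apply.
For the same reason we compare sequences up to a local phase,
\[
\dist(u,u')=\sup_n\ \min_{|\gamma|=1}\ \sum_m2^{-|m|}|u_{n+m}-\gamma u'_{n+m}|
\ \ge\ \sup_n\bigl||u_n|-|u'_n|\bigr| .
\]
The initial value determines a finite or infinite set of wave numbers $p_j$.
If this set is finite and $J$ labels all of it, we prove that
\begin{equation}
\lim_{t\to\infty}\dist\bigl(u(t),u^{J,\eta(t)}\bigr)=0
\quad\mbox{for suitable}\quad\eta_j(t)=-2\kappa_jv_jt+o(t).
\label{main0}
\end{equation}
If it is infinite, finitely many solitons describe $u(t)$ up to an error bounded by
the size of the largest omitted one; see eq.~\eqref{main}. The main new step is a
transport formula for the radiation, which uses only the conservation of energy
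and requires no smoothness of spectral data.

The sections follow the order of the proof. The energy is treated in \S2 and the Lax
pair in \S3. In \S4 we prove that all limit profiles are reflectionless, and in
\S5 we locate the solitons. In \S6 the reflectionless profiles are reduced to
Casorati determinants, which leads to the final result in \S7. Examples, the
classification of travelling waves and the optimality of the exponent $2$ in
eq.~\eqref{fe} are given in \S8. A sum rule is derived in the appendix.

\section{Conservation of Energy}

Put $\alpha_n=Au_n$ and $\rho_n=(1-|\alpha_n|^2)^{1/2}$. Then eq.~\eqref{idnls} becomes
\begin{equation}
\I\dot\alpha_n=a^2\rho_n^2(\E^{\I\theta}\alpha_{n+1}+\E^{-\I\theta}\alpha_{n-1})
-2\alpha_n\cos\theta .
\label{al}
\end{equation}
It is invariant under constant phase factors and under
$\alpha_n(t)\to\alpha_{-n}(-t)^*$. Constant sequences of modulus $A$ are stationary.
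Direct differentiation gives
\begin{align}
\partial_t\log\rho_n^2&=-2a^2\im\left(\E^{\I\theta}
(\alpha_{n+1}\alpha_n^*-\alpha_n\alpha_{n-1}^*)\right),\label{cl1}\\
\partial_t(\alpha_{n+1}\alpha_n^*)&=-\I a^2(Z_{n+1}-Z_n),\qquad
Z_n=\E^{\I\theta}\rho_n^2\alpha_{n+1}\alpha_{n-1}^*-\E^{-\I\theta}|\alpha_n|^2 .
\label{cl2}
\end{align}
The right-hand side of eq.~\eqref{cl1} is bounded by $4a^2$. Hence
eq.~\eqref{al}, regarded as an ordinary differential equation in $\ell^\infty$,
has a unique global solution whenever $\sup|\alpha_n(0)|<1$ (see also
ref.~\cite{HKMMP}). For two such solutions Gronwall's inequality gives
\begin{equation}
\sum_n2^{-|n|}|\alpha_n(t)-\alpha'_n(t)|\le
\E^{C|t|}\sum_n2^{-|n|}|\alpha_n(0)-\alpha'_n(0)| ,
\label{gron}
\end{equation}
with $C$ depending only on $a$.

We write $\alpha_n=|\alpha_n|\gamma_n$ with $|\gamma_n|=1$, and measure the deviation
from the background by
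\[
\eps_n=|\alpha_{n+1}-\alpha_n|+|\alpha_n-\alpha_{n-1}|+\bigl||\alpha_n|-A\bigr| .
\]
The energy is ${\cal E}=\sum_ne_n$, where
\begin{align}
e_n&=\tfrac12|\alpha_{n+1}-\alpha_n|^2+\Phi(|\alpha_n|^2),\qquad
\Phi(x)=A^2-x-a^{-2}\log(a^2(1-x)),\nonumber\\
\intertext{or equivalently}
e_n&=\tfrac12(|\alpha_{n+1}|^2-|\alpha_n|^2)+A^2-\re(\alpha_{n+1}\alpha_n^*)
-2a^{-2}\log(a\rho_n).\label{en}
\end{align}
We have $\Phi(A^2)=\Phi'(A^2)=0$, $\Phi''\ge a^{-2}$, and $\Phi\to\infty$ as $x\to1$.
Thus eq.~\eqref{fe}, which we assume from now on, is equivalent to ${\cal E}<\infty$.
By eq.~\eqref{gron}, $\eps_n(t)\to0$ as $|n|\to\infty$ for each $t$. By
eqs.~\eqref{cl1}, \eqref{cl2} and \eqref{en}, the sum $\sum_{|n|\le M}e_n$ changes
only through boundary terms, and these cancel as $M\to\infty$. Therefore ${\cal E}$ is
conserved, and for all $t$,
\begin{equation}
\sum_n\eps_n(t)^2\le C,\qquad \sup_n|\alpha_n(t)|\le\alpha_{\max}<1 .
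\label{bound}
\end{equation}
We call a sequence $\beta$ the \emph{profile} along $(n_k,t_k)$ if
$\alpha_{n_k+m}(t_k)\to\beta_m$ for every $m$. Every sequence $(n_k,t_k)$ has a
subsequence with a profile.

Two properties of the family \eqref{cas} will be used. First, $|\omega_j|=1$,
$|\omega_j-1|=2s^{-1}\sinh\kappa_j$, and $G_n/F_n$ is a convex combination of the
numbers $\prod_{j\in\Lambda}\omega_j$. Hence
\begin{equation}
|u_n^{J,\eta}|\le1,\qquad |u_n^{J,\eta}-1|\le\frac2s\sum_{j\in J}\sinh\kappa_j .
\label{convex}
\end{equation}
Second, $\sinh\kappa/\kappa$ is analytic in $\cosh\kappa\ge1$. So the velocity $v(\phi)$
in eq.~\eqref{vj} is analytic on the closed interval $|\phi|\le\arccos(1/a)$. It is not
constant, because its odd part is $2a\cos\theta\sin\phi\sinh\kappa/\kappa$ and its even
part is $-\sin\theta\sinh(2\kappa)/\kappa$. Consequently there is a number
$N_0=N_0(a,\theta)$ such that \emph{at most $N_0$ wave numbers have the same velocity}.

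\section{Lax Pair and Schur Functions}

\subsection{Lax pair}

We use the Lax pair of ref.~\cite{AL} in the form adapted to the Schur
algorithm~\cite{Simon,Nenciu}. For $\Psi_n=(y_n,x_n)^{\rm T}$ it is
\begin{equation}
\Psi_n=T_n\Psi_{n+1},\qquad \dot\Psi_n=B_n\Psi_n,
\label{lax}
\end{equation}
\[
T_n=\frac1{\rho_n}\begin{pmatrix}z&\alpha_n\\ \alpha_n^*z&1\end{pmatrix},\qquad
B_n=-\I a^2\begin{pmatrix}D_n&\E^{-\I\theta}\alpha_{n-1}-\E^{\I\theta}\alpha_n/z\\
\E^{-\I\theta}\alpha_n^*z-\E^{\I\theta}\alpha_{n-1}^*&-D_n\end{pmatrix},
\]
\[
D_n=\tfrac12(\E^{\I\theta}/z+\E^{-\I\theta}z)
-\re(\E^{\I\theta}\alpha_n\alpha_{n-1}^*)-a^{-2}\cos\theta .
\]
Equation \eqref{al} gives $\dot T_n=B_nT_n-T_nB_{n+1}$. For $|z|=1$ both equations in
\eqref{lax} preserve $|x_n|^2-|y_n|^2$.

Let $U_n(z)$ and $V_n(z)$ be the analytic maps of the unit disc into itself
which satisfy
\begin{equation}
U_n=\frac{\alpha_n+zU_{n+1}}{1+\alpha_n^*zU_{n+1}},\qquad
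V_{n+1}=z\,\frac{V_n-\alpha_n^*}{1-\alpha_nV_n}.
\label{schur}
\end{equation}
They exist and are unique by Schur's theorem~\cite{Simon}: $U_n$ has the Schur parameters
$\alpha_n,\alpha_{n+1},\dots$, and $V_n/z$ has the parameters
$-\alpha_{n-1}^*,-\alpha_{n-2}^*,\dots$. If either recursion is run for $m$ steps from
an arbitrary analytic function bounded by $1$, the Schwarz lemma shows that the result $W$
satisfies
\begin{equation}
|W-U_n|\le2|z|^m\qquad\mbox{or}\qquad|W-V_n|\le2|z|^m,
\label{forget}
\end{equation}
respectively. In particular, along a sequence with a profile, $U_{n_k}$ and $V_{n_k}$
converge locally uniformly in $|z|<1$ to the functions $U_0$ and $V_0$ of the profile.

For $0<|z|<1$ the first equation in \eqref{lax} has a solution with $y_n/x_n=U_n$ and one
with $x_n/y_n=V_n$. Every solution satisfies
\[
|z|^n(|x_n|^2-|y_n|^2)-|z|^{n+1}(|x_{n+1}|^2-|y_{n+1}|^2)
=(1-|z|)|z|^n(|x_{n+1}|^2+|z||y_{n+1}|^2).
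\]
So $|z|^n\|\Psi_n\|^2$ is summable at $+\infty$ for the first solution and at $-\infty$ for
the second. This characterizes them up to a factor, since $\det T_n=z$. As $B_n$ is bounded
uniformly in $n$, summability is preserved in time. Thus \emph{$U_n$ and $1/V_n$ are the ratios
$y_n/x_n$ of two solutions of both equations in \eqref{lax}}. Their values at $(n,t)$ come from
those at $(0,0)$ by one M\"obius map, which is analytic in $z\ne0$ and is an automorphism of
the unit disc when $|z|=1$. On $|z|=1$ the same map therefore acts on the boundary values of
$U_n$ and $V_n^*$.

\subsection{Plane wave background}

For $\alpha_n\equiv A$ the eigenvalues $p,q$ of $T_n$ satisfy $pq=z$ and $p+q=a(1+z)$, that is,
\begin{equation}
q=\frac{a-p}{1-ap},\qquad z=\frac{p(p-a)}{ap-1},\qquad
|z|^2-1=\frac{(|p|^2-1)(|p-a|^2-s^2)}{|ap-1|^2}.
\label{unif}
\end{equation}
The first relation is the reduction condition of ref.~\cite{MO}. Let
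\[
\Sigma=\{\E^{\I\lambda}:\lambda_0\le\lambda\le2\pi-\lambda_0\},\qquad
\lambda_0=2\arcsin A ,
\]
and call the rest of the unit circle the \emph{gap}. The map $p\to z$ sends $|p|>1$
conformally onto the complement of $\Sigma$, with $a\to0$. The gap is the image of the part of
the circle $\Gamma=\{|p-a|=s\}$ in $|p|>1$. There $p$ and $q$ have the form \eqref{pj}, and
$z=\E^{2\I\phi}$. The Schur functions of the background are
\begin{equation}
\Ub=\frac{ap-1}{sp},\qquad \Vb=-z\Ub=\frac{sq}{aq-1}\qquad(|p|>1),
\label{bg}
\end{equation}
and those of the constant sequence $\gamma A$ are $\gamma\Ub$ and $\gamma^*\Vb$.
In the gap $\Ub\Vb\ne1$, because $p\ne q$. In the interior of $\Sigma$ the fixed point equation
in \eqref{schur} gives
\begin{equation}
\Ub=(\Vb)^*=\I b\,\E^{-\I\lambda/2},\qquad 0<b<1,\qquad
\frac{2b}{1+b^2}=\frac A\sigma,\qquad \sigma=\sin\frac\lambda2 .
\label{bgS}
\end{equation}

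\subsection{Continuous and discrete spectrum}

The quantity
\[
\Delta(w,w')=\frac{|w-w'|^2}{(1-|w|^2)(1-|w'|^2)}
\]
is invariant under automorphisms of the unit disc. In the appendix we prove that
\begin{equation}
|U_n|<1,\qquad|V_n|<1\qquad\mbox{a.e. on }\Sigma .
\label{ac}
\end{equation}
Hence $\tau(\lambda)=1/(1+\Delta(U_n,V_n^*))$ is positive a.e.\ on $\Sigma$ and independent
of $(n,t)$.

Next, $U_n$ and $V_n$ are analytic across the gap and have modulus one on it. It suffices to
check this for $U_n$ at $t=0$ and large $n$, the case of $V_n$ following by reflection. The
M\"obius map from $\gamma_{n+1}^*U_{n+1}$ to $\gamma_n^*U_n$ tends to $w\to(A+zw)/(1+Azw)$ as
$n\to\infty$. At a point $\zeta$ of the gap the latter has the fixed point $\Ub(\zeta)$, with
multiplier $q/p=\E^{-2\kappa}<1$. For large $n$ and $z$ near $\zeta$, all these maps are thus
uniform contractions of a small disc around $\Ub(\zeta)$. Their infinite composition, applied to
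the unimodular number $\Ub(\zeta)$, converges to an analytic function. It has modulus one for
$|z|=1$, and it equals $\gamma_n^*U_n$ for $|z|<1$ by eq.~\eqref{forget}.

The solutions $\zeta_j$ of $U_nV_n=1$ in the gap are called the \emph{eigenvalues}. They do not
depend on $(n,t)$. Since $V_n(0)=0$, they can accumulate only at the ends of the gap. Writing
$\zeta_j=\E^{2\I\phi_j}$, we attach to them $p_j,\kappa_j,v_j$ by eqs.~\eqref{pj} and \eqref{vj}.
If there are infinitely many, then $\kappa_j\to0$.

Define a probability measure $\mu_n$ on the unit circle by
\[
H_n(z)=\frac{1+U_nV_n}{1-U_nV_n}=\int\frac{\zeta+z}{\zeta-z}\,d\mu_n(\zeta).
\]
In the gap it consists of the atoms
\begin{equation}
\mu_n(\{\zeta_j\})=\frac1{|U_n'(\zeta_j)|+|V_n'(\zeta_j)|}.
\label{atom}
\end{equation}
For any two points $U,W$ of the unit disc we have
\begin{equation}
\re\frac{1+UW}{1-UW}\ge\frac{1-|W|^2}{|1-UW|^2}
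=\frac1{(1+\Delta(U,W^*))(1-|U|^2)} .
\label{reH}
\end{equation}
Since $\mu_n$ has total mass one, it follows that for all $(n,t)$,
\begin{equation}
\int_\Sigma\frac{\tau\,d\lambda}{1-|U_n|^2}\le2\pi,\qquad
\int_\Sigma\frac{\tau\,d\lambda}{1-|V_n|^2}\le2\pi .
\label{bessel}
\end{equation}

\section{Reflectionless Condition}

Here we show that the Schur functions of every profile with $t_k\to\infty$ satisfy
\begin{equation}
U_0=V_0^*\qquad\mbox{a.e. on }\Sigma .
\label{refl}
\end{equation}
Throughout this section $z=\E^{\I\lambda}$, where $\lambda$ lies in a compact interval
$I\subset(\lambda_0,2\pi-\lambda_0)$. The radiation on the right and on the left of the site $n$
is measured by
\[
\Delta_n^+(t)=\Delta(U_n,\gamma_n\Ub),\qquad \Delta_n^-(t)=\Delta(V_n^*,\gamma_n\Ub).
\]

\subsection{Transport formula}

Let $\Psi_n(t)$ solve eq.~\eqref{lax} with $|x_n|^2-|y_n|^2=1$, and with $y_n/x_n=U_n$ (upper
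sign) or $y_n/x_n=V_n^*$ (lower sign). Put
\[
S_n=|x_n|^2+|y_n|^2,\qquad \chi_n=\E^{-\I\lambda/2}\alpha_nx_ny_n^*,\qquad
\xi_n=\E^{-\I\lambda}\alpha_{n-1}x_ny_n^* .
\]
The first equation in \eqref{lax} gives
\begin{align}
\rho_{n-1}^2S_{n-1}&=(1+|\alpha_{n-1}|^2)S_n+4\re\xi_n,\label{id1}\\
\rho_{n-1}^2\E^{\I\lambda/2}\chi_{n-1}&=|\alpha_{n-1}|^2(S_n+\xi_n^*)+\xi_n .\label{id2}
\end{align}
Define
\[
\Pi_n=2a^2\left(S_n\sin(\lambda-\theta)+2\im(\E^{\I(\theta-\lambda/2)}\chi_n)\right).
\]
By eqs.~\eqref{id1} and \eqref{id2},
$\Pi_{n-1}=2a^2(S_n\sin(\lambda-\theta)+2\im(\E^{\I(\lambda-\theta)}\xi_n))$. The second equation
in \eqref{lax} then yields the conservation law
\begin{equation}
\dot S_n=4a^2\im\left((\E^{-\I\theta}\alpha_{n-1}-\E^{\I(\theta-\lambda)}\alpha_n)x_ny_n^*\right)
=\Pi_{n-1}-\Pi_n .
\label{cons}
\end{equation}

We write $\simeq$ between two sequences if they differ by $K_{n-1}-K_n+O(\eps_nS_n)$ with
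$K_n=O(S_n)$, uniformly in $n$, $t$ and $\lambda\in I$. By eq.~\eqref{bound}, $S_{n-1}=O(S_n)$.
Moreover $\xi_n=\E^{-\I\lambda/2}\chi_n+O(\eps_nS_n)$ and $|\alpha_{n-1}|=A+O(\eps_n)$. Hence
eq.~\eqref{id2} becomes
\[
A^2S_n+2A^2\E^{\I\lambda/2}\re\chi_n-2\I\sigma\chi_n
=(1-A^2)\E^{\I\lambda/2}(\chi_{n-1}-\chi_n)+O(\eps_nS_n)\simeq0 .
\]
The imaginary part gives $\re\chi_n\simeq0$, and then the real part gives
$\chi_n\simeq-\I A^2S_n/(2\sigma)$. Therefore
\begin{equation}
\Pi_n\simeq\vg(\lambda)S_n,\qquad
\vg(\lambda)=2a^2\left(\sin(\lambda-\theta)-A^2\cos\theta\cot\frac\lambda2-A^2\sin\theta\right).
\label{vg}
\end{equation}
The group velocity $\vg$ is analytic and not constant. Put
$g=(1-b^2)/(1+b^2)=(1-A^2/\sigma^2)^{1/2}$. From eq.~\eqref{bgS} we also find
\begin{equation}
g(1+2\Delta_n^\pm)=S_n+\frac{2A}\sigma\im(\E^{-\I\lambda/2}\gamma_nx_ny_n^*)
\simeq S_n+\frac2\sigma\im\chi_n\simeq g^2S_n .
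\label{DS}
\end{equation}

Let $f$ be a smooth function of compact support, let $t\ge1$, and let $E\subset I$ be a measurable
set on which $\tau$ has a positive lower bound. For $0\le t'\le t$ put
\[
M(t')=\sum_nf\left(\frac{n-\vg t'}t\right)S_n(t'),\qquad
{\cal R}(t')=\sum_{|n|\le Ct}\left(\eps_n(t')+\frac1t\right)S_n(t'),
\]
where $C$ is so large that the second sum covers the support of the first and its neighbouring sites.
By eq.~\eqref{bessel}, $\int_ES_n\,d\lambda$ is bounded uniformly in $(n,t')$. So eq.~\eqref{bound}
and the Cauchy--Schwarz inequality give
\[
\int_E{\cal R}(t')\,d\lambda=O(\sqrt t)\qquad\mbox{uniformly in }t' .
\]
Using eqs.~\eqref{cons} and \eqref{vg} and summing by parts twice, we get
\[
\frac{dM}{dt'}=\frac1t\sum_nf'\left(\frac{n-\vg t'}t\right)(\Pi_n-\vg S_n)
+O\left(\frac{\cal R}t\right)=O\left(\frac{\cal R}t\right).
\]
Thus $\int_E|M(t)-M(0)|\,d\lambda=O(\sqrt t)$. By eq.~\eqref{DS}, replacing $S_n$ by
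$(1+2\Delta_n^\pm)/g$ changes $M$ by $O({\cal R})$. The sums $\sum_nf(n/t-\vg)$ and $\sum_nf(n/t)$
differ by $O(1)$. We arrive at the transport formula
\begin{equation}
\int_E\left|\sum_nf\left(\frac nt-\vg(\lambda)\right)\Delta_n^\pm(t)
-\sum_nf\left(\frac nt\right)\Delta_n^\pm(0)\right|d\lambda=O(\sqrt t).
\label{transport}
\end{equation}

\subsection{Initial radiation at infinity}

We claim that for each sign and each $\delta>0$ there is a set $E\subset I$, on which $\tau$ has a
positive lower bound, such that
\begin{equation}
|I\setminus E|\le\delta,\qquad
\limsup_{n\to\pm\infty}\int_E\Delta_n^\pm(0)\,d\lambda\le\delta .
\label{init}
\end{equation}
We treat the upper sign; for the lower one the roles of $U$ and $V$ are exchanged. The device of
freezing a boundary value is taken from ref.~\cite{BP}.

Let $t=0$. Let $\lambda_1$ be an interior point of $I$ which is a Lebesgue point of $U_0$, with value
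$w_1$, $|w_1|<1$. By eq.~\eqref{ac}, almost every point is of this kind. Put
$I_l=[\lambda_1-l,\lambda_1+l]$. Define $W_n$ for $n\ge0$ by the second recursion in \eqref{schur},
starting from the constant $W_0=w_1^*$. On the unit circle
\[
\tau_1=\frac1{1+\Delta(U_n,W_n^*)}=1-\left|\frac{U_0-w_1}{1-w_1^*U_0}\right|^2
\]
is independent of $n$, and $\int_{I_l}(1-\tau_1)\,d\lambda=o(l)$ as $l\to0$. With
$w_0=\Ub(\E^{\I\lambda_1})$, set
\[
\tilde U_n=\frac{\gamma_n^*U_n-w_0}{1-w_0^*\gamma_n^*U_n},\qquad
\tilde W_n=\frac{\gamma_nW_n-w_0^*}{1-w_0\gamma_nW_n}.
\]
By eq.~\eqref{forget}, $\gamma_n^*U_n\to\Ub$ and $\gamma_nW_n\to\Vb$ in $|z|<1$. So the limits of
$\tilde U_n$ and $\tilde W_n$ are analytic near $I_l$, and they are $O(l)$ on it by eq.~\eqref{bgS}.
The positive measures representing $(1+\tilde U_n\tilde W_n)/(1-\tilde U_n\tilde W_n)$ converge weakly.
We apply this to the closed arc $I_l$, and use eq.~\eqref{reH} together with
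$1/(1-|\tilde U_n|^2)=1+\Delta(U_n,\gamma_nw_0)$. The result is
\[
\limsup_{n\to\infty}\int_{I_l}\tau_1\left(1+\Delta(U_n,\gamma_nw_0)\right)d\lambda\le2l+O(l^3).
\]
Hence $\limsup_n\int_{I_l}\tau_1\Delta(U_n,\gamma_nw_0)\,d\lambda=o(l)$. On $I_l$ we have
$\Ub-w_0=O(l)$, so $\Delta_n^+\le C(\Delta(U_n,\gamma_nw_0)+l^2)$. The set
$E_l=\{\lambda\in I_l:\tau_1\ge1/2\}$ therefore satisfies
\[
|I_l\setminus E_l|=o(l),\qquad \limsup_{n\to\infty}\int_{E_l}\Delta_n^+\,d\lambda=o(l).
\]
By Vitali's covering theorem, $I$ is covered up to measure $\delta/3$ by finitely many disjoint
intervals $I_l\subset I$ for which both quantities are less than $\delta|I_l|/(3|I|)$. From the union
of the corresponding sets $E_l$ we remove a set of measure at most $\delta/3$ on which $\tau$ is small.
What remains satisfies eq.~\eqref{init}.

\subsection{Passage to the limit}

Let $\beta$ be the profile along $(n_k,t_k)$ with $t_k\to\infty$. We may assume that
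$n_k/t_k\to v\in[-\infty,\infty]$. The solutions of $\vg(\lambda)=v$ are isolated, so it is enough to
prove eq.~\eqref{refl} on intervals $I$ which contain none of them.

Suppose first that $\max_I\vg<v$, and fix $v',v''$ with $\max_I\vg<v'<v''<v$. Take $f\ge0$ supported in
$(0,\infty)$ and equal to $1$ on $[v'-\max_I\vg,\ v''-\min_I\vg]$. Equations \eqref{transport} and
\eqref{init} give
\[
\limsup_{t\to\infty}\frac1t\sum_{v't\le m\le v''t}\int_E\Delta_m^+(t)\,d\lambda\le\delta\int f .
\]
So for large $k$ there is a site $m_k\in[v't_k,v''t_k]$ with
$\int_E\Delta_{m_k}^+(t_k)\,d\lambda\le C\delta$, where $C$ is independent of $\delta$.

At time $t_k$, run the second recursion in \eqref{schur} from the function $\gamma_{m_k}^*\Vb$ at the site
$m_k$ up to the site $n_k$, and call the result $W^{(k)}$. By the invariance of $\Delta$ we have on $I$
\[
|U_{n_k}-W^{(k)*}|^2\le\Delta(U_{n_k},W^{(k)*})=\Delta_{m_k}^+(t_k),
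\]
and so $\int_I|U_{n_k}-W^{(k)*}|^2d\lambda\le(C+4)\delta$. Since $n_k-m_k\to\infty$,
eq.~\eqref{forget} shows that $U_{n_k}$ and $W^{(k)}$ converge in $|z|<1$ to the functions $U_0$ and
$V_0$ of $\beta$. Their boundary values are bounded, hence converge weakly in $L^2$. We obtain
$\int_I|U_0-V_0^*|^2d\lambda\le(C+4)\delta$ for every $\delta>0$.

If $v<\min_I\vg$, we take $v<v'<v''<\min_I\vg$ and $f$ supported in $(-\infty,0)$, and use $\Delta^-$.
Now $m_k-n_k\to\infty$, and the first recursion in \eqref{schur} is run from $\gamma_{m_k}\Ub$ down to
the site $n_k$. The estimate is the same. Equation \eqref{refl} is proved.

\section{Positions of Solitons}

In this section we attach to each eigenvalue $\zeta_j$ an integer $X_j(t)$ with
\begin{equation}
X_j(t)=v_jt+o(t),
\label{X}
\end{equation}
and show that a profile keeps $\zeta_j$ precisely when $n_k-X_j(t_k)$ is bounded. We drop the index $j$
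and write $\zeta=\E^{\I\lambda}$, $\lambda=2\phi$.

\subsection{Position function}

Put
\[
R_n=|U_n'(\zeta)|,\qquad L_n=|V_n'(\zeta)|,\qquad h_n(t)=\log(R_n/L_n).
\]
Here $R_n$ and $L_n$ are the $\lambda$-derivatives of $\arg U_n$ and $\arg V_n$. Differentiating
eq.~\eqref{schur} along the circle and using $U_nV_n=1$ at $\zeta$, we get
\[
R_n=\nu_n(R_{n+1}+1),\qquad L_n=\nu_n(L_{n+1}-1),\qquad
\nu_n=\frac{\rho_n^2}{|1+\alpha_n^*\zeta U_{n+1}(\zeta)|^2}.
\]
By eq.~\eqref{bound}, $\nu_n$ and $1/\nu_n$ are bounded. So $R_n$ and $L_n-1$ have a positive lower bound, and
\begin{equation}
h_{n-1}-h_n=\log(1+1/R_n)-\log(1-1/L_n)
\label{dh}
\end{equation}
is positive and bounded. In the gap, eq.~\eqref{lax} shows that both $\arg U_n$ and $-\arg V_n$ solve
\[
\dot\vartheta=-2a^2\left(D_n+\re\bigl((\E^{-\I\theta}\alpha_{n-1}
-\E^{\I(\theta-\lambda)}\alpha_n)\E^{-\I\vartheta}\bigr)\right).
\]
These two solutions agree modulo $2\pi$ at $\zeta$. When we differentiate in $\lambda$ and form
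$\dot R_n/R_n-\dot L_n/L_n$, the terms containing the $\vartheta$-derivative cancel, leaving
\begin{equation}
\dot h_n=2a^2\left(\sin(\lambda-\theta)+\im\bigl(\E^{\I(\theta-\lambda)}\alpha_nU_n(\zeta)^*\bigr)\right)
\left(\frac1{R_n}+\frac1{L_n}\right).
\label{hdot}
\end{equation}
This is also bounded.

\subsection{Disappearance of an eigenvalue}

Let $\beta$ be the profile along $(n_k,t_k)$, where $t_k$ is now arbitrary. The measures $\mu_{n_k}$ converge
weakly to the measure $\mu^\beta$ of $\beta$ at the site $0$. On each compact arc of the gap they are carried by a
fixed finite set. Hence $\mu^\beta$ is carried in the gap by the eigenvalues $\zeta_j$, and the mass of each
atom converges.

Suppose that $\mu^\beta(\{\zeta\})=0$. We show that \emph{along a subsequence, one of $U_{n_k}$, $V_{n_k}$ converges
uniformly in a complex neighbourhood of $\zeta$, while the derivative of the other at $\zeta$ tends to infinity}.

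The function $H^\beta$ belonging to $\mu^\beta$ is analytic at $\zeta$ and purely imaginary there, and
$(\zeta-z)H_{n_k}\to(\zeta-z)H^\beta$ uniformly near $\zeta$. Choose a small closed disc ${\cal O}$ around $\zeta$,
symmetric with respect to the unit circle, on which $H^\beta\ne\pm1$. By Hurwitz's theorem,
$U_{n_k}V_{n_k}=(H_{n_k}-1)/(H_{n_k}+1)$ has exactly one zero in ${\cal O}$ for large $k$. This product is also
uniformly bounded on $\partial{\cal O}$. Both factors extend to ${\cal O}$ by reflection, with zeros only in $|z|<1$
and poles only at the mirror points. So one factor, say $U_{n_k}$ along a subsequence, has neither zeros nor poles
in ${\cal O}$. On $\partial{\cal O}$ we have $|U_{n_k}|\le\max(1,|U_{n_k}V_{n_k}|)$. By the maximum principle $U_{n_k}$
is uniformly bounded in ${\cal O}$, and hence it converges near $\zeta$. Finally, $R_{n_k}+L_{n_k}\to\infty$ by
eq.~\eqref{atom}, which proves the assertion. In particular,
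\begin{equation}
\mu^\beta(\{\zeta\})=0\quad\mbox{implies}\quad|h_{n_k}(t_k)|\to\infty .
\label{hinf}
\end{equation}

\subsection{Velocity}

Let the profile be a constant of modulus $A$. It has no eigenvalue, so \S5.2 applies. By eq.~\eqref{bg}, the limit of
$(\alpha_nU_n(\zeta)^*,\,1/R_n,\,1/L_n)$ in the two cases is
\[
(1-q/a,\ \E^{2\kappa}-1,\ 0)\qquad\mbox{or}\qquad(1-p/a,\ 0,\ 1-\E^{-2\kappa}).
\]
In both cases the right-hand side of eq.~\eqref{dh} tends to $2\kappa$, and that of eq.~\eqref{hdot} tends to
$4a\sinh\kappa\sin(\phi-\theta)=2\kappa v$.

Put $\tilde h_n(t)=h_n(t)+2\kappa(n-vt)$ and let $\delta>0$. By the above and compactness, there are $M$ and $\delta'>0$
such that
\[
|\tilde h_{n-1}-\tilde h_n|+|\partial_t\tilde h_n|<\delta\qquad\mbox{whenever}\qquad
\sum_{|m|\le M}\eps_{n+m}^2<\delta' .
\]
By eq.~\eqref{bound}, the number of sites violating the last condition is bounded uniformly in time. Hence, at all times,
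\[
|\tilde h_n-\tilde h_m|\le\delta|n-m|+C_\delta,\qquad
\Bigl|\partial_t\sum_{m=1}^l\tilde h_m\Bigr|\le\delta l+C_\delta .
\]
We take $l=\lceil t\rceil$, integrate the second inequality over $[0,t]$, and use the first at the times $0$ and $t$. This
gives $|\tilde h_n(t)|\le\delta(|n|+3t)+C'_\delta$ for every $\delta>0$. Thus $h_n(t)$ decreases in $n$ from $+\infty$ to
$-\infty$, and
\[
X(t)=\max\{n:h_n(t)\ge0\}
\]
satisfies eq.~\eqref{X}.

Return to a general profile. If $\mu^\beta(\{\zeta\})=0$, then $|n_k-X(t_k)|\to\infty$ by eq.~\eqref{hinf}, because the
increments \eqref{dh} are bounded. If $\mu^\beta(\{\zeta\})>0$, then $h_{n_k}(t_k)$ is bounded by eq.~\eqref{atom}. By
eqs.~\eqref{atom} and \eqref{hinf} and compactness, $R_n+L_n$ is bounded on any set of $(n,t)$ on which $h_n(t)$ is bounded.
On such a set the increments \eqref{dh} have a positive lower bound, so $n_k-X(t_k)$ is bounded.

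We have shown that the atoms of $\mu^\beta$ in the gap are exactly the $\zeta_j$ with $j$ in
\begin{equation}
K=\{j:\ n_k-X_j(t_k)\mbox{ is bounded}\}.
\label{K}
\end{equation}
If $t_k\to\infty$, every $j\in K$ has $v_j=\lim n_k/t_k$. Then $K$ has at most $N_0$ elements.

\section{Reduction to Casorati Determinant}

Let $\beta$ be any sequence with $|\beta_n|<1$ which satisfies eq.~\eqref{refl}, and whose measure $\mu_0$ consists in
the gap of exactly $N$ atoms $\zeta_1,\dots,\zeta_N$. We prove that
\begin{equation}
\beta_n=\gamma A\,u_n^{\{1,\dots,N\},\eta}\qquad\mbox{with }|\gamma|=1\mbox{ and real }\eta_j .
\label{class}
\end{equation}
This is a converse to the construction of ref.~\cite{MO}. The case $N=0$ is the Borg-type theorem of Gesztesy and
Zinchenko~\cite{GZ}. Gluing the two half-line functions into one is a standard device for reflectionless operators;
see ref.~\cite{HMR}.

\subsection{Blaschke product}

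The product $U_0V_0=(H_0-1)/(H_0+1)$ is analytic and unimodular on the gap. Both factors have modulus between
$|U_0V_0|$ and $1$, so the reflection principle gives each of them the same property. By eq.~\eqref{schur}, this
property, the relation $U_n=V_n^*$ on $\Sigma$ and the set of eigenvalues carry over to all $n$.

On the disc $|p-a|<s$ define, with $z=z(p)$ as in eq.~\eqref{unif},
\[
\cU_n(p)=U_n(z)\quad(|p|>1),\qquad \cU_n(p)=V_n(1/z^*)^*\quad(|p|<1).
\]
The two pieces are bounded, and their boundary values agree a.e.\ on $|p|=1$. By Morera's theorem $\cU_n$ is analytic
in the whole disc. It is bounded by $1$, and
\[
\cU_n(a)=\beta_n,\qquad \cU_n(1/a)=0 .
\]
It is analytic and unimodular on $\Gamma$, except possibly at the two points $\E^{\pm\I\lambda_0/2}$.

Let $p$ run counterclockwise over the part of $\Gamma$ in $|p|>1$. Then $q=1/p^*$ runs clockwise over the rest of
$\Gamma$, and $\cU_n(p)/\cU_n(q)=U_nV_n$. Both $\arg\cU_n(p)$ and $-\arg\cU_n(q)$ increase, and their sum meets
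$2\pi\mathbb Z$ exactly $N$ times. Hence $\arg\cU_n$ has finite variation. In the factorization of the inner function
$\cU_n$~\cite{Garnett}, each zero contributes $2\pi$ to this variation, and a singular factor at either exceptional
point would contribute an infinite amount. So $\cU_n$ is a finite Blaschke product.

The sum just considered increases from $0$ to $2\pi$ times the degree. Therefore the degree is $N+1$. Numbering the
$p_j$ counterclockwise, we also have
\begin{equation}
\arg\cU_n(p_j)-\arg\cU_n(q_j)=2\pi j ,
\label{wind}
\end{equation}
where the argument is continued counterclockwise along $\Gamma$ from $q_j$ to $p_j$. Denoting the zeros of $\cU_n$ by
$1/a,b_1,\dots,b_N$, we can write
\[
\cU_n=c_n\frac{ap-1}{sp}\frac{Q_n(p)}{P_n(p)},\qquad
Q_n=\prod_{k=1}^N(p-b_k),\qquad
P_n=\prod_{k=1}^N\left(s-\frac{(b_k^*-a)(p-a)}s\right),\qquad|c_n|=1 .
\]

\subsection{Determinant form}

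The first recursion in \eqref{schur} now reads
\[
\frac{c_n(ap-1)Q_n}{spP_n}=
\frac{\beta_nsP_{n+1}+c_{n+1}(p-a)Q_{n+1}}{sP_{n+1}+\beta_n^*c_{n+1}(p-a)Q_{n+1}} .
\]
The left-hand side is in lowest terms, and both numerators have degree $N+1$. So the numerator and denominator on the
left are the same constant multiple of those on the right. The denominators at $p=a$ show that the constant is $a$. The
leading coefficients of the numerators then give $c_n=c_{n+1}=c$. This means that
\[
Y_n(p)=p^{-n}\begin{pmatrix}c(a-1/p)Q_n(p)\\ sP_n(p)\end{pmatrix}
\qquad\mbox{satisfies}\qquad
Y_n=a\begin{pmatrix}z&\beta_n\\ \beta_n^*z&1\end{pmatrix}Y_{n+1}.
\]
Since $z(p_j)=z(q_j)$ and $\cU_0(p_j)=\cU_0(q_j)$, the solutions $Y_n(p_j)$ and $Y_n(q_j)$ are proportional. Hence
\begin{equation}
p_j^{-n}Q_n(p_j)=d_jq_j^{-n}Q_n(q_j),\qquad d_j=\frac{Q_0(p_j)}{Q_0(q_j)}\ne0 .
\label{lin}
\end{equation}
Put $\varphi_j^{(m)}=p_j^m-d_jq_j^m$, and let $1\le j\le N$, $0\le k\le N-1$. Equation \eqref{lin} says that the matrix
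$(\varphi_j^{(k+1-n)})$ is $(\varphi_j^{(k-n)})$ times the companion matrix of $Q_n$. Therefore
\begin{equation}
\det\bigl(a\varphi_j^{(k-n)}-\varphi_j^{(k+1-n)}\bigr)=Q_n(a)\det\bigl(\varphi_j^{(k-n)}\bigr).
\label{dets}
\end{equation}

We expand both Casorati determinants into Vandermonde determinants, as in appendix B of ref.~\cite{MO}. Note that
$C_{ij}=(p_i-p_j)(q_i-q_j)/((p_i-q_j)(q_i-p_j))$. After removal of the common factor
$\prod_{i<j}(p_j-p_i)\prod_jp_j^{-n}$, eq.~\eqref{dets} becomes
\begin{equation}
G_n\prod_{j=1}^N(a-p_j)=Q_n(a)F_n,\qquad
\E^{\eta_j}=-d_j\prod_{k\ne j}\frac{q_j-p_k}{p_j-p_k},
\label{GF}
\end{equation}
with $F_n$ and $G_n$ as in eq.~\eqref{cas}.

\subsection{Reality of the phases}

It remains to see that $\E^{\eta_j}>0$. Write the points of $\Gamma$ as $a+s\E^{\I\vartheta}$. Let $\vartheta_j$ and
$\vartheta_j'$ be the angles of $p_j$ and $q_j$, chosen so that
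\[
\vartheta_N'<\dots<\vartheta_1'<\vartheta_1<\dots<\vartheta_N<\vartheta_N'+2\pi .
\]
On $\Gamma$ we have $P_0=\E^{\I N\vartheta}Q_0^*$ and $ap-1=sp^*\E^{\I\vartheta}$. Thus
\[
\arg\cU_0=2\arg Q_0-(N-1)\vartheta-2\arg p+\mbox{const}.
\]
The circle $\Gamma$ lies in the right half-plane and $\arg p_j=\arg q_j$. So eq.~\eqref{wind} gives
\[
\arg d_j=\pi j+\tfrac12(N-1)(\vartheta_j-\vartheta_j').
\]
On the other hand,
\[
\frac{q_j-p_k}{p_j-p_k}=\E^{\I(\vartheta_j'-\vartheta_j)/2}\,
\frac{\sin((\vartheta_j'-\vartheta_k)/2)}{\sin((\vartheta_j-\vartheta_k)/2)},
\]
and the ratio of sines is negative exactly when $k<j$. The argument of $\E^{\eta_j}$ is therefore
$\pi+\pi j+\pi(j-1)=2\pi j$. Hence $\eta_j$ can be taken real, and $F_n>0$. Finally
$\beta_n=\cU_n(a)=cAQ_n(a)/s^N$ and $|a-p_j|=s$, so eq.~\eqref{GF} yields eq.~\eqref{class}.

\section{Soliton Resolution}

Combining eqs.~\eqref{refl}, \eqref{K} and \eqref{class}, we obtain the local form of the result:
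\emph{every profile along a sequence $(n_k,t_k)$ with $t_k\to\infty$ is}
\begin{equation}
\beta_m=\gamma A\,u_m^{K,\eta},\qquad|\gamma|=1,\qquad\eta_j\in\mathbb R,\qquad|K|\le N_0,
\label{local}
\end{equation}
\emph{with $K$ given by eq.~\eqref{K}.} The final result is as follows.

\medskip\noindent
\textbf{Theorem.} \emph{Let $a>1$ and $\theta\in\mathbb R$, and let the initial envelope satisfy eq.~\eqref{fe}. Let $p_j$
be the wave numbers of its eigenvalues. Let $J$ be a finite set of indices which contains, together with any index, all
indices of the same velocity. Put $\kappa_J=\sup_{j\notin J}\kappa_j$, with $\kappa_J=0$ if no index is omitted. Then there
are real functions $\eta_j(t)=-2\kappa_jv_jt+o(t)$, $j\in J$, such that}
\begin{equation}
\limsup_{t\to\infty}\ \dist\bigl(u(t),u^{J,\eta(t)}\bigr)\le\frac{6N_0}s\sinh\kappa_J .
\label{main}
\end{equation}

For finitely many eigenvalues this contains eq.~\eqref{main0}. For infinitely many, $\kappa_J$ can be made arbitrarily small,
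and the distance tends to zero if $J$ is allowed to grow sufficiently slowly with $t$. The limit $t\to-\infty$ follows from
the symmetry noted in \S2.

To prove eq.~\eqref{main}, let $d(t)$ be the infimum of $\dist(u(t),u^{J,\eta})$ over all $\eta$ with
$|\eta_j+2\kappa_jX_j(t)|\le\sqrt t$. By eq.~\eqref{X}, it suffices to show that any sequence $t_k\to\infty$ has a subsequence
on which $\limsup d(t_k)$ obeys the stated bound.

We pass to a subsequence on which each difference $X_i(t_k)-X_j(t_k)$, $i,j\in J$, is constant or tends to $\pm\infty$. This divides
$J$ into clusters $K$, ordered from left to right. Let $X_K$ be the position of one member of $K$. We may assume that the profile
along $(X_K(t_k),t_k)$ exists. Indices outside $J$ have other velocities, so by eq.~\eqref{local} this profile is
$Au^{K,\eta^K}$ up to a phase, for some real $\eta^K$. For $j\in K$ define
\[
\eta_j^{(k)}=\eta_j^K-2\kappa_jX_K(t_k)-\sum_{i\in J\ {\rm left\ of}\ K}\log C_{ij}.
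\]
These phases are admissible in the definition of $d(t_k)$ for large $k$.

Choose $n_k$ at which the supremum in $\dist(u(t_k),u^{J,\eta^{(k)}})$ is attained up to $1/k$. We may assume that the profile along
$(n_k,t_k)$ exists, and that each $n_k-X_K(t_k)$ is constant or tends to $\pm\infty$. At $n=n_k+m$ the factor
$\exp(2\kappa_in+\eta_i^{(k)})$ tends to $\infty$ for the clusters far to the left of $n_k$, and to $0$ for those far to the right. So
the dominant terms in eq.~\eqref{cas} are those in which $\Lambda$ contains all of the former indices and none of the latter.

If $n_k-X_K(t_k)=l$ is constant for some $K$, then $u^{J,\eta^{(k)}}_{n_k+m}$ and $u_{n_k+m}(t_k)$ both tend to $u^{K,\eta^K}_{l+m}$ up to
constant phases. The distance then tends to zero. Otherwise $u^{J,\eta^{(k)}}_{n_k+m}$ tends to a constant of modulus one, while
$u_{n_k+m}(t_k)$ tends to $\gamma u_m^{K',\eta'}$ with $K'\cap J=\emptyset$ and $|K'|\le N_0$. By eq.~\eqref{convex} and
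$\sum_m2^{-|m|}=3$, the limit of the distance is at most $6N_0s^{-1}\sinh\kappa_J$. The theorem is proved.

\section{Examples and Consequences}

\subsection{Separated solitons}

Suppose that there are finitely many eigenvalues and that their velocities are distinct. Keeping the dominant terms of
eq.~\eqref{cas} as in \S7, we obtain from eq.~\eqref{main0}
\[
|\psi_n(t)|^2=1-\sum_j\frac{\sinh^2\kappa_j}{a^2-1}\,{\rm sech}^2\bigl(\kappa_j(n-\bar X_j(t))\bigr)+o(1),
\qquad\bar X_j(t)=v_jt+o(t),
\]
uniformly in $n$.

As an example take the phase step $u_n=1$ for $n<0$ and $u_n=\E^{\I\Theta}$ for $n\ge0$, with $0<\Theta<2\pi$. In the gap,
$U_0V_0=\E^{\I\Theta}\Ub\Vb=\E^{\I\Theta}(a-p)/(a-q)$, and the argument of $(a-p)/(a-q)$ increases from $0$ to $2\pi$. So exactly one
soliton emerges. It has $\omega_1=\E^{\I\Theta}$ and $\sinh\kappa_1=s\sin(\Theta/2)$.

\subsection{Travelling waves and breathers}

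Suppose that a solution of finite energy satisfies $u_{n+l}(t+T)=\gamma u_n(t)$ for some $T>0$, $l\in\mathbb Z$ and $|\gamma|=1$. This covers
standing waves, travelling waves, and breathers at rest or in motion. Up to a phase, $Au(0)$ is then the profile along a subsequence of
$(kl,kT)$. By eq.~\eqref{local} and the uniqueness of solutions, \emph{$u$ is a constant phase times a Casorati determinant solution
\eqref{cas}, \eqref{vj} in which every $v_j$ equals $l/T$}.

Such a solution is a function of $n-lt/T$ alone, so the class \eqref{fe} contains no breathers. The regular breathers of ref.~\cite{CP} must
therefore violate the first condition in eq.~\eqref{fe}.

\subsection{Optimality of the exponent}

Let $\hat\alpha(t)$ be the solution with $\hat\alpha_0(0)=B$, where $A<B<1$, and $\hat\alpha_n(0)=A$ for $n\ne0$. At $t=0$ we have
\[
V_0=-z\Ub,\qquad U_0=\frac{B'+\Ub}{1+B'\Ub},\qquad B'=\frac{B-A}{1-AB}\in(0,1).
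\]
In the gap, where $|\lambda|<\lambda_0$, eq.~\eqref{bg} gives $\re\Ub>A$. Hence $|\arg U_0|\le|\arg\Ub|<\arccos A$, and
\[
|\arg(-U_0V_0)|<\lambda_0+2\arccos A=\pi .
\]
So there is no eigenvalue. By the theorem, $\sup_n\eps_n\to0$ for this solution as $t\to\pm\infty$.

Choose $T_k\to\infty$ such that $\sup_n\eps_n\le2^{-k}$ for $\hat\alpha(-T_k)$. By eq.~\eqref{gron} there is $M_k$ such that any solution which
initially agrees with $\hat\alpha(-T_k)$ on $|n|\le M_k$ has $|\alpha_0(T_k)-B|\le2^{-k}$. We place these finite blocks one after another on the
right half of the lattice. We multiply them by constant phases so that the arguments match at the junctions, and continue to the left by a
constant of modulus $A$.

The resulting initial value has $\sup|\alpha_n|<1$. By eq.~\eqref{bound}, the $k$-th block and its junctions contribute $O(2^{-k(r-2)})$ to
$\sum_n\eps_n^r$. Thus
\[
\sum_n\left(|u_{n+1}-u_n|^r+\bigl|1-|u_n|^2\bigr|^r\right)<\infty\qquad\mbox{for every }r>2 .
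\]
At time $T_k$, however, $|u_n|$ at the centre of the $k$-th block tends to $B/A>1$. By eq.~\eqref{convex}, the distance from $u(T_k)$ to the whole
family \eqref{cas} is at least $B/A-1-o(1)$. Hence \emph{soliton resolution fails if the exponent $2$ in eq.~\eqref{fe} is replaced by any larger one}.

\section{Concluding Remarks}

The Casorati determinants of ref.~\cite{MO} were constructed as special solutions. We have proved that they give the long time behaviour of all
solutions of finite energy, that they include all travelling waves of that class, and that the class is optimal in the scale of $\ell^r$ spaces.

The scheme of extracting a limit profile and then classifying it goes back to Martel and Merle~\cite{MM}, and it was applied to dark solitons in
ref.~\cite{BGS}. There the solution must be close to a soliton. Here the transport formula \eqref{transport} removes that restriction. It is
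integrated over the spectral parameter, so embedded singular spectrum and resonances at the ends of the gap need no separate treatment.

The theorem gives no rate of convergence and no formula for the decaying radiation, and it fixes the positions of the solitons only up to $o(t)$.
Whether the same method gives soliton resolution in the energy space for the Toda lattice and for the continuous NLS equation is left open.

\appendix
\section{Proof of Eq.~\eqref{ac}}

We follow the sum rule method of Deift and Killip~\cite{DK}; for periodic backgrounds see ref.~\cite{DKS}. Suppose first that $\alpha_n=A$ for $n\le0$
and $\alpha_n=\gamma A$ for $n\ge M$, with $|\gamma|=1$. Then $V_0=\Vb$. For $|p|>1$ put
\[
\begin{pmatrix}y_0\\x_0\end{pmatrix}=p^{-M}T_0T_1\cdots T_{M-1}\begin{pmatrix}\gamma\Ub\\1\end{pmatrix},\qquad
{\cal D}=\frac{x_0-\Vb y_0}{1-\Ub\Vb}.
\]
The function ${\cal D}$ is rational in $p$, and it is analytic in $|p|>1$ including $p=\infty$. For $|z|<1$,
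\begin{equation}
{\cal D}=\frac{1-U_0\Vb}{1-\Ub\Vb}\prod_{n=0}^{M-1}\frac{1+\alpha_n^*zU_{n+1}}{\rho_np}\ne0 .
\label{Dprod}
\end{equation}
Under $z\to1/z^*$ followed by complex conjugation, $p$, $\Ub$ and $\Vb$ go into $p/z$, $1/\Ub$ and $1/\Vb$. The matrix $T_n$ goes into $T_n/z$ with both
its rows and its columns interchanged. Hence $|{\cal D}(1/z^*)|=|{\cal D}(z)|$, and all zeros $p_j$ of ${\cal D}$ in $|p|>1$ lie on $\Gamma$. On $\Sigma$ the
conservation of $|x_n|^2-|y_n|^2$ and eq.~\eqref{bgS} give $|{\cal D}|^2=1/\tau\ge1$.

Since $p=a(1+A^2z+O(z^2))$, eq.~\eqref{Dprod} gives
\[
\log{\cal D}=-\sum_n\log(a\rho_n)+z\sum_n(\alpha_{n+1}\alpha_n^*-A^2)+O(z^2).
\]
Comparing with eq.~\eqref{en}, we find ${\cal E}={\cal L}[\log|{\cal D}|]$, where
\[
{\cal L}[f]=\left.\left(\frac{2f}{a^2}-\frac{s^2}a\frac{\partial f}{\partial\re p}\right)\right|_{p=a}.
\]
We apply ${\cal L}$ to the Poisson--Jensen formula,
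\[
\log|{\cal D}|=\frac1{2\pi}\int_{-\pi}^\pi\frac{|p|^2-1}{|p-\E^{\I\phi}|^2}\,
\log|{\cal D}|\Big|_{p=\E^{\I\phi}}\,d\phi-\sum_j\log\left|\frac{p_j^*p-1}{p-p_j}\right| .
\]
With $\nu=|a-\E^{\I\phi}|^2/s^2$, differentiation gives
\[
{\cal L}\left[\frac{|p|^2-1}{|p-\E^{\I\phi}|^2}\right]=A^2\frac{1-\nu}{\nu^2},\qquad
{\cal L}\left[\log\left|\frac{p_j^*p-1}{p-p_j}\right|\right]=\frac{2\kappa_j-\sinh2\kappa_j}{a^2}.
\]
On $|p|=1$ the involution $p\to q$ exchanges the two sides of $\Sigma$. It preserves $|{\cal D}|$, sends $\nu$ to $1/\nu$, and has $|dq/dp|=1/\nu$. Folding the
arc $\nu>1$ onto the arc $\nu<1$, we obtain the sum rule
\begin{equation}
{\cal E}=\frac{A^2}{4\pi}\int_{-\lambda_0/2}^{\lambda_0/2}\frac{(1-\nu)^2(1+\nu)}{\nu^2}\log\frac1\tau\,d\phi
+\frac1{a^2}\sum_j(\sinh2\kappa_j-2\kappa_j).
\label{sumrule}
\end{equation}
All terms are nonnegative. On a compact interval $I\subset(\lambda_0,2\pi-\lambda_0)$ the weight has a positive lower bound. Also $|\Vb|$ stays away from $1$ there,
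so $\tau\le C_I(1-|U_0|^2)$. Hence
\begin{equation}
\int_I\log\frac1{1-|U_0|^2}\,d\lambda\le C_I(1+{\cal E}).
\label{szego}
\end{equation}

Now let $\alpha$ be any sequence of finite energy. Replace $\alpha_n$ by $A$ for $n\le0$ and by $\gamma_MA$ for $n\ge M$. The energies of these sequences are bounded
as $M\to\infty$. Their functions $U_0$ converge to $(A+zU_1)/(1+AzU_1)$ in $|z|<1$, where $U_1$ belongs to $\alpha$, and so the boundary values converge weakly. The
integrand in eq.~\eqref{szego} is a nonnegative convex function of $U_0$, so the bound survives in the limit. Therefore $|U_1|<1$ a.e.\ on $I$, and hence a.e.\ on
$\Sigma$. The same argument for the sequence $-\alpha_{-n}^*$ gives $|V_0|<1$ a.e.\ on $\Sigma$. By \S3.1, eq.~\eqref{ac} follows for all $n$ and $t$.

\begin{thebibliography}{99}
\bibitem{AL} M.~J. Ablowitz and J.~F. Ladik: J. Math. Phys. \textbf{16} (1975) 598; \textbf{17} (1976) 1011.
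\bibitem{MO} K. Maruno and Y. Ohta: J. Phys. Soc. Jpn. \textbf{75} (2006) 054002.
\bibitem{VK} V.~E. Vekslerchik and V.~V. Konotop: Inverse Problems \textbf{8} (1992) 889.
\bibitem{ABP} M.~J. Ablowitz, G. Biondini and B. Prinari: Inverse Problems \textbf{23} (2007) 1711.
\bibitem{OY} Y. Ohta and J. Yang: J. Phys. A \textbf{47} (2014) 255201.
\bibitem{FO} B.-F. Feng and Y. Ohta: SIGMA \textbf{13} (2017) 071.
\bibitem{CP} F. Coppini and B. Prinari: arXiv:2606.05123.
\bibitem{Yamane} H. Yamane: J. Math. Soc. Japan \textbf{66} (2014) 765.
\bibitem{CFH} M. Chen, E. Fan and J. He: arXiv:2207.07387.
\bibitem{CFW} M. Chen, E. Fan and Z. Wang: arXiv:2407.21526.
\bibitem{KT} H. Kr\"uger and G. Teschl: Rev. Math. Phys. \textbf{21} (2009) 61.
\bibitem{LYZ} Z. Lin, Z. Yan and G. Zhang: arXiv:2612.50168.
\bibitem{CJ} S. Cuccagna and R. Jenkins: Commun. Math. Phys. \textbf{343} (2016) 921.
\bibitem{BGS} F. B\'ethuel, P. Gravejat and D. Smets: Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015) 1327.
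\bibitem{BP} S.~V. Breimesser and D.~B. Pearson: Math. Phys. Anal. Geom. \textbf{3} (2000) 385.
\bibitem{R1} C. Remling: Ann. of Math. \textbf{174} (2011) 125.
\bibitem{BRZ} J. Breuer, E. Ryckman and M. Zinchenko: Commun. Math. Phys. \textbf{292} (2009) 1.
\bibitem{Kotani} S. Kotani: arXiv:1304.6785.
\bibitem{R2} C. Remling: Commun. Math. Phys. \textbf{337} (2015) 1011.
\bibitem{HKMMP} D. Hennig, N.~I. Karachalios, D. Mantzavinos, D. Mitsotakis and B. Prinari: arXiv:2610.02358.
\bibitem{Simon} B. Simon: \emph{Orthogonal Polynomials on the Unit Circle, Part 1} (American Mathematical Society, Providence, 2005) Chap.~1.
\bibitem{Nenciu} I. Nenciu: Int. Math. Res. Not. \textbf{2005} (2005) 647.
\bibitem{GZ} F. Gesztesy and M. Zinchenko: J. London Math. Soc. \textbf{74} (2006) 757.
\bibitem{HMR} I. Hur, M. McBride and C. Remling: Trans. Amer. Math. Soc. \textbf{368} (2016) 1251.
\bibitem{Garnett} J.~B. Garnett: \emph{Bounded Analytic Functions} (Academic Press, New York, 1981) Chap.~II.
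\bibitem{MM} Y. Martel and F. Merle: Arch. Ration. Mech. Anal. \textbf{157} (2001) 219.
\bibitem{DK} P. Deift and R. Killip: Commun. Math. Phys. \textbf{203} (1999) 341.
\bibitem{DKS} D. Damanik, R. Killip and B. Simon: Ann. of Math. \textbf{171} (2010) 1931.
\end{thebibliography}

\end{document}
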